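\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\m}{\mathfrak m}
\newcommand{\RG}{R\Gamma}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\fo}{\mathrm{f}}

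\begin{document}

\title{The period mapping, formal Lubin-Tate space, and the dualizing spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The period mapping of Hopkins and Gross presents projective space as the quotient by isogeny of the generic fibre of the Lubin-Tate space of height $n$. We show that, for the rational equivariant cohomology of homogeneous vector bundles, the generic fibre can be replaced by the formal scheme itself. In degrees at most $2n-3$, isogenies can moreover be replaced by isomorphisms. This range is sharp, and for irreducible bundles we compute the cohomology in all degrees. One consequence is the rational homotopy of the $K(n)$-local dualizing spectrum at every height and prime.
\end{abstract}

\maketitle

\section*{Introduction}

The main theorem of Hopkins and Gross \cite{HG} says that the crystalline period mapping is an \'etale, equivariant map from the generic fibre of Lubin-Tate space to projective space, and that its fibres are the isogeny classes. Analytic cohomology, taken equivariantly for all isogenies, can therefore be computed on projective space. The theorem has been extended to other $p$-divisible groups and to infinite level \cite{RZ,SW}, again as a statement about generic fibres.

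The modules which occur in homotopy theory consist of formal sections, not analytic ones. Since the periods have unbounded denominators, the theorem does not directly control the cohomology of these modules. Even for the structure sheaf, the rational cohomology was found only recently, by Barthel, Schlank, Stapleton and Weinstein \cite{BSSW}.

We prove here that the cohomological form of the theorem of Hopkins and Gross holds for formal sections, after inverting $p$, for every homogeneous bundle, height and prime. We also determine what is lost when one uses only the automorphisms of the formal group. For the canonical bundle the result gives the divisible part of the homotopy of the monochromatic layers of the sphere.

\section{Formal groups}

\subsection{Formal sections and the map to projective space}

Let $F_0$ be a one-dimensional formal group of height $n\ge2$ over an algebraically closed field $k$ of characteristic $p$. Write $W=W(k)$, $K=W[1/p]$, $D=\operatorname{End}(F_0)\otimes\Q$ and $G=\operatorname{Aut}(F_0)$. The deformation space of $F_0$ is $X=\operatorname{Spf}A$, where $A\simeq W[[u_1,\dots,u_{n-1}]]$ has maximal ideal $\m$. The universal additive extension of the universal deformation gives a sequence of $G$-equivariant bundles
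\[
0\to\N\to\M\to\cL\to0
\]
of ranks $n-1$, $n$, $1$, where $\cL=\omega^{-1}$ is the Lie algebra of the deformation. On the generic fibre $X_K$ the bundle $\M$ is trivialized by its space $V_K$ of horizontal sections. The position of $\N$ defines the period mapping $\Phi:X_K\to\PP$ to the space of hyperplanes in $V_K$.

By \cite[Theorem 1]{HG}, $\Phi$ is \'etale and $G$-equivariant, and for $T\in D^\times$ one has $T\Phi(a)=\Phi(b)$ exactly when some $p^NT$ deforms to an isogeny $F_a\to F_b$. The map is also surjective. We use these facts in the following form \cite[\S23]{GH}, \cite[\S6]{SW}. Put
\[
J=\{g\in\GL_n(\Q_p)\mid\det g\in\Z_p^\times\},\qquad U_0=\GL_n(\Z_p),
\]
and let $X_\infty\to X_K$ be the $U_0$-torsor of bases of the Tate module. Then \emph{$X_\infty\to\PP$ is a $G$-equivariant $J$-torsor}. For a compact open subgroup $U\subset J$ put $X_U=X_\infty/U$.

A \emph{homogeneous bundle} is a $\GL(V_K)$-equivariant vector bundle $\E$ on $\PP$. It is given by an algebraic representation of the stabilizer of a hyperplane. Applying an integral form of this representation to $\N\subset\M$ gives a finite free $A$-module $E$ with $G$-action, unique up to commensurability, whose generic fibre is $\Phi^*\E$. The irreducible bundles give the modules
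\begin{equation}\label{irr}
E=S_\lambda(\N)\otimes\omega^{i},
\end{equation}
where $S_\lambda$ is an irreducible representation of $\GL_{n-1}$ and $i\in\Z$. The bundle $\Omega^j$ gives $\bigwedge^j\N\otimes\omega^j=\Omega^j_{A/W}$ \cite[\S1.2]{HG}.

For $U\subset U_0$, the space $X_U$ is the generic fibre of a finite normal $A$-algebra $A_U$, which is \'etale after inverting $p$. The \emph{formal sections} of $\E$ at level $U$ are
\[
\E^\fo(U)=E\otimes_AA_U[1/p]\ \subset\ H^0(X_U,\Phi^*\E).
\]
The isogenies which define the action of $J$ exist over the rings $A_U$ \cite{Dr}. So the union of the $\E^\fo(U)$ is stable under $J$, and more generally under the stabilizer of $X_\infty$ in $\GL_n(\Q_p)\times D^\times$. We define $\E^\fo(U)$ for every compact open $U\subset J$ by taking invariants. Conjugating by this stabilizer, we may assume in any statement about a single $U$ that $U\subset U_0$. The cohomology of $G$ with values in $\E^\fo(U)$ means the continuous cohomology of a stable lattice, with its $\m$-adic topology, tensored with $\Q$.

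Fix a chamber of the Bruhat-Tits building which contains the vertex fixed by $U_0$, and let $U_\sigma\subset J$ be the stabilizer of a face $\sigma$. The $n$ vertices give $n$ copies of $X_K$, and the other faces give spaces of chains of isogenies. The simplicial coboundary defines complexes $C^\bullet(\E)\subset C^\bullet_\an(\E)$, with
\[
C^a(\E)=\bigoplus_{\dim\sigma=a}\E^\fo(U_\sigma),\qquad
C_\an^a(\E)=\bigoplus_{\dim\sigma=a}H^0(X_{U_\sigma},\Phi^*\E).
\]
The building is contractible. Its chain complex, twisted by the torsor $X_\infty$, is therefore a resolution of the constant sheaf $\Z$ on $\PP$. For every \'etale or pro-\'etale sheaf $\cG$ this gives
\begin{equation}\label{descent}
\RG(\PP,\cG)=\operatorname{Tot}_\sigma\RG(X_{U_\sigma},\cG).
\end{equation}
The $X_U$ are Stein, so $C^\bullet_\an(\E)$ computes $H^*(\PP,\E)$. Its continuous $G$-hypercohomology is the equivariant cohomology $H^*_G(\PP,\E)$. This is the cohomological form of the theorem of Hopkins and Gross. We strengthen it as follows.

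\begin{thm}\label{main}
Let $\E$ be a homogeneous bundle on $\PP$.

\textup{(i)} The inclusion of formal sections in analytic sections induces an isomorphism
\[
H^*(G,C^\bullet(\E))\xrightarrow{\ \sim\ }H_G^*(\PP,\E).
\]
For $\E=\Omega^j$ the inclusion $C^\bullet(\E)\subset C^\bullet_\an(\E)$ is itself a quasi-isomorphism.

\textup{(ii)} The map
\[
\Phi^*:H^q_G(\PP,\E)\to H^q(G,E)\otimes\Q,
\]
obtained from \textup{(i)} by restricting to the vertex fixed by $U_0$, is bijective for $q\le2n-3$ and injective for $q=2n-2$. It is not surjective for $\E=\Omega^1$ and $q=2n-2$.
\end{thm}

In particular, homomorphisms and extensions between homogeneous bundles are the same on $\PP$ as over $A[1/p]$, when both are taken $G$-equivariantly. The next theorem covers the degrees outside the range of (ii). Put
\[
e_m(x)=\prod_{s=1}^m(1+x^{2s-1}),\qquad e_0(x)=1 .
\]

\begin{thm}\label{betti}
Let $\E$ be an irreducible homogeneous bundle. Then $H^*(G,E)\otimes\Q=0$ unless $\E=\Omega^j$ with $0\le j\le n-1$. The Poincar\'e polynomial of $H^*(G,\Omega^j_{A/W})\otimes\Q$ over $K$ is
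\[
P_{n,j}(x)=\sum x^{\,j-a+n^2-n_0^2-\dots-n_a^2}\;e'_{n_0}\,e_{n_1-1}\cdots e_{n_a-1}.
\]
The sum is over all sequences of positive integers with $n_0+\dots+n_a=n$ and $n_0\ge n-j$. Here $e'_{n_0}=e_{n_0}$ if $n_0=n-j$, and $e'_{n_0}=e_{n_0-1}$ otherwise.
\end{thm}

For example,
\begin{equation}\label{examples}
P_{n,0}=e_n,\qquad P_{n,1}=(x+x^{2n-2})\,e_{n-1},
\end{equation}
and $P_{n,j}(1)=2^{n-j+1}3^{j-1}$ for $j\ge1$.

\begin{rem}
The group $G$ cannot be omitted from Theorem \ref{main}(i). Take $\E=\cO(1)$. If one nonzero element of $V_K$ were a formal section, then all would be, since $V_K$ is irreducible. A fibre of $\Phi$ would then be a zero-dimensional closed subscheme of $\operatorname{Spec}A[1/p]$, hence finite. But the fibres are copies of $J/U_0$.

We do not treat arbitrary open subgroups of $G$, and we do not determine the torsion in the cohomology. The subgroup of elements of reduced norm one is treated in \S\ref{normone}.
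\end{rem}

\begin{rem}
(1) The closest earlier result is the main theorem of \cite{BSSW}, which is the case $\E=\cO$ of Theorem \ref{betti}. We take from that paper the idea of comparing formal and pro-\'etale cohomology up to bounded torsion, and of passing to Drinfeld's space by the isomorphism of the two towers \cite{Fal,Far,SW}. The powers of $\omega$ are studied in this way, using the Hodge-Tate map, in \cite{Cyc}, with which the line bundle cases here may overlap.

(2) We make the passage with compact supports. This replaces the semistable model of Drinfeld's space by the rational linear subspaces in its complement, where any homogeneous bundle can be handled by Bott's theorem. The resolution used for this is Orlik's \cite{Or}. It was applied to $p$-adic \'etale cohomology in \cite{CDHN}.
\end{rem}

In the proofs, a module is called \emph{negligible} if it is killed by a power of $p$, and $\approx$ denotes isomorphism modulo negligible modules. We use the fact that a derived $p$-complete module which is $p$-power torsion is negligible \cite{Bh}.

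\subsection{Bounded differential forms}

Let $\Oh^+\subset\Oh$ be the completed structure sheaves on the pro-\'etale site, and let $(i)$ denote a Tate twist. Let $\epsilon\in H^1(\operatorname{Gal}(\bar K/K),\Z_p)$ be the logarithm of the cyclotomic character. For a smooth rigid space over $K$, the projection $\nu$ to the \'etale site satisfies
\begin{equation}\label{scholze}
R^q\nu_*\Oh(i)=\Omega^i\quad(q=i,\ i+1),\qquad R^q\nu_*\Oh(i)=0\quad\text{otherwise}
\end{equation}
\cite[6.16--6.20]{Sch}. Here $\Omega^i=0$ for $i<0$, and multiplication by $\epsilon$ identifies the two copies of $\Omega^i$. The following lemma is proved in \cite{BSSW} for $i=0$ and $U=U_0$, and our argument is modelled on the one there.

\begin{lem}\label{disc}
Let $U\subset U_0$ and $i\ge0$. The group $H^q(X_U,\Oh^+(i))$ is negligible unless $q=i$ or $i+1$. In these two degrees its map to $H^q(X_U,\Oh(i))=\Omega^i(X_U)$ has negligible kernel, and its image is commensurable with $\Omega^i_{A/W}\otimes A_U$.
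\end{lem}

\begin{proof}
First let $U=U_0$. For $m\ge1$ let $B_m\subset X_K$ be the closed polydisc of radius $|p|^{1/m}$, and let $A_m$ be its ring of power-bounded functions. Over the completed algebraic closure $C$ of $K$, the space $B_m$ is the generic fibre of a formal affine space $\operatorname{Spf}R_m$, and
\[
pR_m\subset A_m\widehat\otimes_W\cO_C\subset R_m .
\]
On a smooth formal scheme over $\cO_C$, the $j$th direct image of $\Oh^+$ from the generic fibre agrees with $\Omega^j(-j)$ up to a power of $p$ which depends only on $p$ and the dimension \cite[Theorem 8.3]{BMS}. Hence
\[
H^j(B_{m,C},\Oh^+)\approx(\Omega^j_{A/W}\otimes_AA_m)\,\widehat\otimes_W\,\cO_C(-j),
\]
compatibly with the Galois action and uniformly in $m$.

By Tate's theorem \cite{Ta}, the Galois cohomology of $\cO_C(s)$ is negligible for $s\ne0$, and is $\approx W\oplus W\epsilon$ for $s=0$. Also, $A_m$ is a completed direct sum of copies of $W$. The Hochschild-Serre spectral sequence therefore gives the assertion of the lemma for $B_m$, with the lattice $\Omega^i_{A/W}\otimes A_m$ and with bounds independent of $m$.

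The inverse system $(A_m)$ is pro-isomorphic to the system
\[
\prod_\alpha p^{-\lfloor|\alpha|/m\rfloor}W\cdot u^\alpha,
\]
each factor of which is eventually constant. So $\varprojlim A_m=A$ and $\varprojlim^1A_m=0$. The Milnor sequence gives the lemma for $X_K$.

For general $U$, let $\pi:X_U\to X_K$ be the projection. Let $\sum a_s\otimes b_s$ be the separability idempotent of $A_U[1/p]$ over $A[1/p]$. The formula $f=\sum a_s\operatorname{Tr}(b_sf)$ shows that $A_U\otimes_A\Oh^+\to\pi_*\Oh^+$ has negligible kernel and cokernel. Since $A_U[1/p]$ is projective, multiplication by some power of $p$ on $A_U$ factors through a finite free $A$-module. Hence $H^q(X_U,\Oh^+(i))\approx A_U\otimes_AH^q(X_K,\Oh^+(i))$.
\end{proof}

\begin{prop}\label{forms}
The inclusion $C^\bullet(\Omega^i)\subset C^\bullet_\an(\Omega^i)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
For each $\sigma$ take the cone of
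\[
\RG(X_{U_\sigma},\Oh^+(i))[1/p]\to\RG(X_{U_\sigma},\Oh(i)).
\]
By \eqref{descent}, the total complex of these cones is the corresponding cone for $\PP$. It is acyclic, because $\PP$ is quasi-compact and separated. By Lemma \ref{disc} its spectral sequence has two rows, numbered $i$ and $i+1$, each equal at $E_1$ to $C^\bullet_\an(\Omega^i)/C^\bullet(\Omega^i)$. If this quotient had cohomology, the first nonzero group in row $i$ of $E_2$ would survive.
\end{proof}

\subsection{Compact supports and the canonical bundle}

Let $U\subset U_0$. On the quotient stack $[X_U/G]$ define
\[
\cR(E,U)=R\varprojlim_m\RG_c\bigl([X_U/G],\,E\otimes_A\cO^+/p^m\bigr).
\]
The $m$th term is the cohomology of $G$ with values in the complex of discrete $G$-modules $\RG_c(X_U,E\otimes\cO^+/p^m)$.

\begin{prop}\label{dual}
Suppose that $\cR(E,U)[1/p]$ has finite-dimensional cohomology, with Poincar\'e polynomial $b(x)=\sum b_qx^q$. Then
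\[
H^s\bigl(G,H^n_\m(E\otimes A_U)\bigr)\approx(K/W)^{c_s},\qquad\text{where}\quad\sum c_sx^s=\frac{b(x)}{x^{n-1}(1+x)},
\]
and $H^{n^2-s}\bigl(G,(\E^\vee\otimes\Omega^{n-1})^\fo(U)\bigr)$ has dimension $c_s$.
\end{prop}

\begin{proof}
Put $M=E\otimes A_U$ and $\cG=E\otimes\cO^+/p^m$. For $r<1$ let $Y_r\subset X_U$ be the complement of the closure of $\{\max|u_s|\le r\}$. There is a triangle of complexes of $A$-modules
\[
\RG_c(X_U,\cG)\to\RG(X_U,\cG)\to\varinjlim_{r\to1}\RG(Y_r,\cG).
\]
We apply the local cohomology functor $\RG_\m$. On these complexes it is the direct limit over $N$ of the Koszul complexes on $u_1^N,\dots,u_{n-1}^N$.

The first term is unchanged, because a power of $\m$ kills $\cG$ on any quasi-compact open subset. For the third term, fix $N$ and take $r^N\ge|p|$. Locally on $Y_r$, the ideal of $\cO^+$ generated by the $u_s^N$ contains $p$. So the $n$ cohomology sheaves of the Koszul complex of $\cG$ are killed by $p$, and its hypercohomology is killed by $p^n$. Thus
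\[
\RG_c(X_U,\cG)\approx\RG_\m\RG(X_U,\cG),
\]
uniformly in $m$.

By Lemma \ref{disc}, the natural map $M\oplus M\epsilon\to\RG(X_U,E\otimes\Oh^+)$ is a quasi-isomorphism modulo negligible modules. Also $H^a_\m(M)$ is negligible for $a\ne n$, since $M[1/p]$ is projective. Taking the direct limit over $m$, we find that
\[
H^q_c(X_U,E\otimes\cO/\cO^+)\approx H^n_\m(M)\qquad(q=n-1,\ n),
\]
and that the other groups are negligible. These identifications are natural, hence $G$-equivariant, and $\epsilon$ carries the first group to the second. The class $\epsilon$ is defined on $[X_U/G]$, so the Hochschild-Serre spectral sequence degenerates modulo negligible modules. Modulo these, $H^q_c([X_U/G],E\otimes\cO/\cO^+)$ is therefore an extension of $H^{q-n}(G,H^n_\m(M))$ by $H^{q-n+1}(G,H^n_\m(M))$.

On the other hand, choose a map $\bigoplus W^{b_q}[-q]\to\cR(E,U)$ which is a rational quasi-isomorphism. Its cone is derived $p$-complete, and so has negligible cohomology. Tensoring with $\Q_p/\Z_p$ gives
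\[
H^q_c([X_U/G],E\otimes\cO/\cO^+)\approx(K/W)^{b_q}.
\]
The first assertion follows.

The residue pairing gives a $G$-isomorphism
\[
\Hom_W(H^n_\m(M),K/W)=\Hom_A(M,\Omega^{n-1}_{A/W}).
\]
A torsion-free open normal pro-$p$ subgroup of $G$ is an orientable Poincar\'e duality group of dimension $n^2$ \cite{La}. Hence $H^{n^2-s}(G,\Hom_A(M,\Omega^{n-1}_{A/W}))\approx W^{c_s}$. Finally, $A_U[1/p]$ is self-dual under the trace form.
\end{proof}

\subsection{Drinfeld's space}

For $I\subset\{1,\dots,n-1\}$, let $\Fl_I$ be the profinite set of flags in $\Q_p^n$ whose members have the dimensions in $I$. For $0\le i\le n-1$ put
\[
\cT_i(U)=\operatorname{Tot}_{I\subset\{i+1,\dots,n-1\}}\RG\bigl(U,\mathcal C(\Fl_I,K)\bigr).
\]
Here $\mathcal C$ denotes continuous functions, the term $I$ is placed in degree $|I|$, and the maps come from forgetting members of a flag.

We recall two classical facts. First, by Bott's theorem \cite{Bo}, the cohomology of an irreducible homogeneous bundle on projective space has no $\GL_n$-invariants unless the bundle is some $\Omega^j$. In that case the cohomology is $K$, in degree $j$.

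Second, let $Q\subset\GL_n$ be a parabolic subgroup with Levi algebra $\mathfrak l$, let $H\subset Q(\Q_p)$ be compact and open, and let $N$ be a bounded complex of finite-dimensional algebraic representations of $Q$. Then
\begin{equation}\label{lazard}
H^*(H,K)=H^*(\mathfrak l,K),\qquad H^*(H,N)=H^*(H,K)\otimes H^*_{\mathrm{alg}}(Q,N).
\end{equation}
Indeed, Lazard's theorem \cite{La} identifies the cohomology of $H$ with that of the Lie algebra of $Q$, because $Q$ is connected. One then applies the Hochschild-Serre spectral sequence for the nilradical. In the same way, $H^*(G,N)=H^*(\mathfrak{gl}_n,K)\otimes N^{\GL(V_K)}$ for an algebraic representation $N$ of $\GL(V_K)$.

\begin{prop}\label{drinfeld}
Let $\E$ be irreducible and $U\subset U_0$. Then $\cR(E,U)[1/p]$ is acyclic unless $\E=\Omega^i$ for some $i$. In that case
\[
\cR(E,U)[1/p]\simeq\cT_i(U)[-i]\oplus\cT_i(U)[-i-1].
\]
\end{prop}

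\begin{proof}
Write $E$ as in \eqref{irr}. Let $\PP'$ be the space of lines in $K^n$, with tautological line $\ell$ and quotient bundle $\cQ$, both with their standard integral structures. Let $\cH\subset\PP'$ be the complement of the $\Q_p$-rational hyperplanes. The Hodge-Tate sequence
\[
0\to\cL\otimes\Oh(1)\to\Oh^{\,n}\to\N\otimes\Oh\to0
\]
on $X_\infty$ defines a $J$-equivariant map $X_\infty\to\cH$. The isomorphism of the two towers says that this map is a $G$-torsor \cite[\S7]{SW}. Hence
\[
[X_U/G]=[\cH/U].
\]
Under this identification $\cL\otimes\Oh(1)$ becomes $\ell\otimes\Oh$, and $\N\otimes\Oh$ becomes $\cQ\otimes\Oh$. The integral Hodge-Tate maps of a $p$-divisible group and of its dual have cokernels killed by a power of $p$ which is independent of the group \cite[II.1.1]{Far}, \cite{Far2}. So the two integral structures on each bundle are commensurable, uniformly on $X_\infty$. We may therefore compute $\cR(E,U)[1/p]$ on $[\cH/U]$, using the sheaves
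\[
\cG=\F\otimes\cO^+(i)/p^m,\qquad\F=S_\lambda(\cQ)\otimes\ell^{-i}.
\]
These sheaves are defined on all of $\PP'$.

For a flag in $\Fl_I$, denote its smallest member by $S$, with $S=\Q_p^n$ if $I$ is empty. Let $\PP(S)\subset\PP'$ be the space of lines in $S\otimes K$. Let $Z_I\to\Fl_I$ be the profinite family of the spaces $\PP(S)$, and let $f_I:Z_I\to\PP'$ be the projection. With $\iota$ the inclusion of $\cH$, the complex
\begin{equation}\label{orlik}
0\to\iota_!\cG\to\cG\to\bigoplus_{|I|=1}f_{I*}f_I^*\cG\to\dots\to\bigoplus_{|I|=n-1}f_{I*}f_I^*\cG\to0
\end{equation}
is exact. To see this, note that $f_I$ is quasi-compact and separated with profinite fibres. So it has no higher direct images, and the stalk of $f_{I*}f_I^*\cG$ at a geometric point $y$ consists of the locally constant $\cG_y$-valued functions on the flags with $y\in\PP(S)$. If $y\in\cH$, only the empty flag occurs. Otherwise there is a smallest rational subspace $S_y$ with $y\in\PP(S_y)$, and it is proper. Adjoining $S_y$ to a flag then exhibits the complex of stalks as the cone of an isomorphism.

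The sheaf $\cO^+/p^m$ pulls back under $f_I$ to $\cO^+/p^m$. The stack $[Z_I/U]$ is a finite disjoint union of stacks $[\PP(S)/H]$, one for each $U$-orbit in $\Fl_I$, where $H$ is open in the stabilizer $Q(\Q_p)$ of a flag. These stacks are quasi-compact. So, on passing to the limit over $m$ and inverting $p$, the resolution \eqref{orlik} gives
\begin{equation}\label{cube}
\cR(E,U)[1/p]\simeq\operatorname{Tot}_{I\subset\{1,\dots,n-1\}}\RG\bigl([Z_I/U],\F\otimes\Oh(i)\bigr).
\end{equation}

By \eqref{scholze}, the contribution of $[\PP(S)/H]$ is built from two copies, shifted by $i$ and $i+1$, of
\[
\RG\bigl(H,\RG(\PP(S),\F\otimes\Omega^i_{\PP(S)})\bigr).
\]
It vanishes unless $0\le i<\dim S$, so assume these inequalities. We have
\[
\F\otimes\Omega^i_{\PP(S)}=S_\lambda(\cQ)\otimes\textstyle\bigwedge^i(S/\ell)^\vee .
\]
By \eqref{lazard} we need the algebraic $Q$-equivariant cohomology of this bundle. This is the $\GL_n$-invariant part of its cohomology on the variety of flags $\ell\subset S\subset\cdots$. Project that variety to $\PP'$. By the Borel-Weil theorem, the derived direct image of $\bigwedge^i(S/\ell)^\vee$ is $\bigwedge^i\cQ^\vee$. We are left with
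\[
H^*\bigl(\PP',S_\lambda(\cQ)\otimes\textstyle\bigwedge^i\cQ^\vee\bigr)^{\GL_n}.
\]
The bundle here is a sum of bundles $S_\mu(\cQ)$, with no twist by $\ell$. Such a bundle is equivariantly isomorphic to $\Omega^j=\bigwedge^j\cQ^\vee\otimes\ell^j$ only if $j=0$ and $\mu=0$. By Bott's theorem the group therefore vanishes unless $S_\lambda=\bigwedge^i$, that is, unless $\E=\Omega^i$. In that case it is spanned by the identity of $\bigwedge^i\cQ$, in degree $0$.

Now let $\E=\Omega^i$. The identity of $\bigwedge^i\cQ$ defines a class in $H^i([\PP'/U],\F\otimes\Oh(i))$. Multiplication by this class gives maps
\[
\RG\bigl(U,\mathcal C(\Fl_I,K)\bigr)\otimes(K\oplus K\epsilon)[-i]\to\RG\bigl([Z_I/U],\F\otimes\Oh(i)\bigr),
\]
which form a map of diagrams indexed by $I$. We have just seen that these are quasi-isomorphisms for $I\subset\{i+1,\dots,n-1\}$, and that the target is acyclic for all other $I$. The proposition follows from \eqref{cube}.
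\end{proof}

The cohomology of $\cT_i(U)$ is finite-dimensional, by Shapiro's lemma and \eqref{lazard}. The operation $\E\mapsto\E^\vee\otimes\Omega^{n-1}$ permutes the irreducible bundles and exchanges $\Omega^j$ with $\Omega^{n-1-j}$. Propositions \ref{dual} and \ref{drinfeld} thus give the cohomology at every level of the tower.

\begin{cor}\label{level}
Let $\E$ be irreducible and $U\subset U_0$. Then $H^*(G,\E^\fo(U))=0$ unless $\E=\Omega^j$ for some $j$, and
\[
\dim H^q\bigl(G,(\Omega^j)^\fo(U)\bigr)=\dim H^{n^2+j-q}\bigl(\cT_{n-1-j}(U)\bigr).
\]
\end{cor}

\subsection{The Betti numbers}

\begin{proof}[Proof of Theorem \ref{betti}]
By Corollary \ref{level} it remains to compute $\cT_i(U_0)$ for $i=n-1-j$. The group $U_0$ is transitive on $\Fl_I$. So the term $I$ is the cohomology of the standard parabolic $Q_I(\Z_p)$, or equally of its block diagonal Levi subgroup. Lazard's comparison replaces it by the cochain complex of the Levi algebra $\mathfrak l_I$. This in turn may be replaced by the subcomplex of invariant forms, on which the differential is zero. Each replacement is compatible with restriction to smaller Levi subgroups. Hence $\cT_i(U_0)$ is quasi-isomorphic to the complex formed by the groups $H^*(\mathfrak l_I,K)$ and the restriction maps.

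We pass to the dual complex. Recall that
\[
\Lambda_m=H_*(\mathfrak{gl}_m,K)=\textstyle\bigwedge(\xi_1,\dots,\xi_m),\qquad|\xi_s|=2s-1,
\]
and that block sum of matrices induces the multiplication of $\bigwedge(\xi_1,\xi_2,\dots)$. Form the ring and the ideal
\[
R=\bigoplus_{m\ge0}\Lambda_mt^m,\qquad N=\bigoplus_{m>i}\Lambda_mt^m .
\]
A set $I$ with $a$ elements is the same as a decomposition $n=n_0+\dots+n_a$ with $n_0>i$. Its term in the dual complex is $\Lambda_{n_0}\otimes\dots\otimes\Lambda_{n_a}$, and the differential multiplies adjacent factors. This is the part of $t$-degree $n$ of the bar complex computing $\Tor^R(N,K)$.

The element $t$ is central and is not a zero divisor on $R$ or $N$. So
\[
\Tor^R(N,K)=\Tor^{R/t}(N/t,K).
\]
We have $R/t=K\oplus\mathfrak a$, where
\[
\mathfrak a=\bigoplus_{m\ge1}(\Lambda_m/\Lambda_{m-1})t^m,\qquad
N/t=\Lambda_{i+1}t^{i+1}\oplus\bigoplus_{m>i+1}(\Lambda_m/\Lambda_{m-1})t^m .
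\]
For $m,m'\ge1$ we have $\Lambda_m\Lambda_{m'}=\Lambda_{\max(m,m')}\subset\Lambda_{m+m'-1}$. Hence $\mathfrak a$ annihilates both $\mathfrak a$ and $N/t$, and the bar complex over $R/t$ has zero differential. Thus
\[
\Tor_a^R(N,K)=(N/t)\otimes\mathfrak a^{\otimes a}.
\]

The Poincar\'e polynomial of $\Lambda_m/\Lambda_{m-1}$ is $f_m=x^{2m-1}e_{m-1}$. So that of $\cT_{n-1-j}(U_0)$ is
\begin{equation}\label{T}
T_{n,j}(x)=\sum x^af'_{n_0}f_{n_1}\cdots f_{n_a},
\end{equation}
summed as in the theorem, where $f'_{n_0}=e_{n_0}$ if $n_0=n-j$, and $f'_{n_0}=f_{n_0}$ otherwise. Corollary \ref{level} gives $P_{n,j}(x)=x^{n^2+j}T_{n,j}(1/x)$. The stated formula follows from the identities $x^{m^2}e_m(1/x)=e_m(x)$ and $x^{m^2}f_m(1/x)=e_{m-1}(x)$.
\end{proof}

\subsection{Comparison with projective space}

\begin{proof}[Proof of Theorem \ref{main}]
The second sentence of (i) is Proposition \ref{forms}. The first sentence of (i) says that a certain cone is acyclic. The first sentence of (ii) says that the cone of $\Phi^*$ has no cohomology in degrees $\le2n-3$. Both conditions are stable under extensions of bundles, so we may assume that $\E$ is irreducible.

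The complex $C^\bullet_\an(\E)$ consists of Fr\'echet spaces and has finite-dimensional cohomology. It is therefore strict, and there is a spectral sequence
\[
H^a(G,H^b(\PP,\E))\Rightarrow H_G^{a+b}(\PP,\E).
\]
If $\E$ is none of the $\Omega^j$, these groups vanish by the theorems of Bott and Lazard. The groups $H^*(G,\E^\fo(U_\sigma))$ vanish by Corollary \ref{level}, and there is nothing more to prove.

Now let $\E=\Omega^j$. Choose $G$-stable lattices forming a subcomplex of $C^\bullet(\E)$. They are countably based pseudocompact $W$-modules, and continuous cochains are exact on such modules. So there is a spectral sequence of the same kind for $C^\bullet(\E)$. By Proposition \ref{forms} the cohomology groups of the complex of lattices are rationally finite-dimensional. Being $p$-complete, they are finitely generated modulo negligible modules. The same proposition now shows that the two spectral sequences agree at $E_2$. This proves (i).

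For (ii), we claim that for $b\le2n-3$ the dimension of $H^b(G,\E^\fo(U))$ is independent of $U$. If $j=0$ this holds for all $b$, since $\cT_{n-1}(U)=\RG(U,K)$. Let $j\ge1$. A term of $\cT_{n-1-j}(U)$ with $|I|=a\ge1$ contributes only in degrees at most
\[
a+\dim\mathfrak l_I\le2a+(n-a)^2\le n^2-2n+3 .
\]
In higher degrees the cohomology of $\cT_{n-1-j}(U)$ is therefore that of $\mathfrak{gl}_n$. Since $n^2+j-b\ge n^2-2n+4$, the claim follows from Corollary \ref{level}.

For $U'\subset U$, averaging shows that $H^b(G,\E^\fo(U))\to H^b(G,\E^\fo(U'))$ is injective. By the claim it is bijective for $b\le2n-3$. Consider the spectral sequence provided by (i),
\[
E_1^{a,b}=\bigoplus_{\dim\sigma=a}H^b(G,\E^\fo(U_\sigma))\Rightarrow H^{a+b}_G(\PP,\E).
\]
Each row with $b\le2n-3$ is the cochain complex of a simplex with constant coefficients. Hence $H^q_G(\PP,\E)=E_2^{0,q}$ for $q\le2n-2$. The projection of $E_2^{0,q}$ to one vertex is injective for all $q$, because the face maps are injective, and it is bijective for $q\le2n-3$.

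Finally, $H^*_G(\PP,\Omega^1)$ has Poincar\'e polynomial $xe_n=(x+x^{2n})e_{n-1}$. By \eqref{examples}, the cokernel of $\Phi^*$ in degree $2n-2$ has dimension one.
\end{proof}

\subsection{The elements of norm one}\label{normone}

Let $G^1\subset G$ be the kernel of the reduced norm. The line bundle $\bigwedge^n\M$ is trivial as a $G^1$-bundle \cite[\S1.2]{HG}.

\begin{prop}\label{G1}
Let $\E$ be irreducible. Then $H^*(G^1,E)\otimes\Q=0$ unless $\E$ is a twist of some $\Omega^j$ by a power of $\bigwedge^nV_K$. In that case its Poincar\'e polynomial is $P_{n,j}(x)/(1+x)$. In particular, $H^*(G^1,\omega^t)\otimes\Q\ne0$ exactly when $t=0$ or $t=n$.
\end{prop}

\begin{proof}
The central subgroup $Z=1+2p\Z_p$ acts on $E$ by a character $z^c$, and $G'=G^1\times Z$ is open in $G$. Let $\psi$ be the character of $G'$ which is trivial on $G^1$ and equal to $z^{-c}$ on $Z$. Then
\[
H^q(G',E\otimes\psi)\simeq H^q(G^1,E)\oplus H^{q-1}(G^1,E).
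\]
Proposition \ref{dual} holds, with the same proof, for $G'$ and for coefficients twisted by $\psi^{\pm1}$.

The determinant map makes $X_\infty$ a space over $K(\mu_{p^\infty})$. The groups $G$ and $U_0$ act on this field through the reduced norm and the determinant, up to inversion \cite{St}. So $X_\infty/G'=\cH_{K'}$ for a finite subextension $K'$. We repeat the proof of Proposition \ref{drinfeld} over $K'$, where $\psi$ becomes a Galois character of weight $\pm c/n$.

If $n\nmid c$, this weight is not an integer, and all terms of \eqref{cube} vanish by Tate's theorem. If $n\mid c$, twisting by a power of $\bigwedge^n\M$ reduces us to $c=0$. The coefficients in the term $I$ are then tensored with $K'$, on which $Q_I(\Z_p)$ acts through the determinant with invariants $K$. By Lazard's theorem the cohomology of this term is unchanged. So $G'$ and $G$ give the same Betti numbers, and Theorem \ref{betti} applies.
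\end{proof}

\section{The dualizing spectrum}

Let $M_nS^0$ be the $n$th monochromatic layer of the sphere, that is, the fibre of $L_nS^0\to L_{n-1}S^0$. Its Brown-Comenetz dual is the dualizing spectrum $L_{K(n)}I_n$, whose Morava module Hopkins and Gross identified with a shift of the canonical bundle \cite[\S2]{HG}. Define polynomials $\theta_m(x)$ by
\[
\sum_{m\ge0}\theta_m(x)z^m=\Bigl(1-\sum_{m\ge1}x^{2m}e_{m-1}(x)z^m\Bigr)^{-1}.
\]
Thus $\theta_1=x^2$ and $\theta_2=2x^4+x^5$, and $\theta_m(1)=3^{m-1}$ for $m\ge1$.

\begin{cor}
For every prime $p$ and every $n\ge2$, the group $\pi_{-q}M_nS^0$ is the direct sum of $(\Q_p/\Z_p)^{r_q}$ and a group of bounded exponent, where
\[
\sum_qr_qx^q=\theta_n(x)+x\,\theta_{n-1}(x).
\]
Dually, $\pi_qL_{K(n)}I_n\otimes\Q$ has dimension $r_q$ over $\Q_p$. The sum of the $r_q$ is $4\cdot3^{n-2}$.
\end{cor}

\begin{proof}
The spectral sequence of \cite[\S2.2]{HG} for the sphere is
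\[
H^s\bigl(G,H^n_\m(\omega^t)\bigr)\Rightarrow W\otimes\pi_{2t-s-n}M_nS^0 .
\]
It stops at a finite page and induces a finite filtration on each homotopy group. For $t\ne0$ the groups on the left are killed by $(1+2p)^{|t|}-1$, because a central element of $G$ acts trivially on cohomology. Hence
\[
W\otimes\pi_{-s-n}M_nS^0\approx H^s(G,H^n_\m(A)).
\]
By Propositions \ref{dual} and \ref{drinfeld} with $\E=\cO$, the right side is $\approx(K/W)^{c_s}$, where $\sum c_sx^s=x^{1-n}T_{n,n-1}(x)$. The ring $W$ is faithfully flat over $\Z_p$, and a divisible subgroup of an abelian group is a direct summand. So the homotopy groups have the stated form, with $\sum r_qx^q=xT_{n,n-1}(x)$.

Now $\theta_n$ is the sum of $\prod(xf_{n_s})$ over all ordered decompositions of $n$. For $j=n-1$, the factor $f'_{n_0}$ in \eqref{T} equals $f_{n_0}$ except that $f'_1=1+f_1$. Therefore $xT_{n,n-1}=\theta_n+x\theta_{n-1}$.
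\end{proof}

\begin{rem}
For $n=2$ there are divisible summands in degrees $-3,-4,-4,-5$. For $p\ge5$ this agrees with the calculations of Shimomura-Yabe and Behrens \cite{SY,Be}. Hovey \cite{Ho} observed that the chromatic splitting conjecture predicts $3^{n-1}$ divisible summands in $\pi_*L_nS^0$. The total $3^{n-1}+3^{n-2}$ found above for the fibre of $L_nS^0\to L_{n-1}S^0$ is consistent with that prediction, and its proof does not use the conjecture.
\end{rem}

\end{document}
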